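\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\vol}{\mathrm{vol}}

\title{The Optimal Complexity of Higher Order Sampling\\ under a Log-Sobolev Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a factor $d^{o(1)}$, how many evaluations of a potential $U$ and its higher derivatives are needed to sample from $\pi\propto e^{-U}$ on $\R^d$. The target satisfies a log-Sobolev inequality with constant $\alpha$, and $U$ is H\"older smooth of order $s\in(2,4]$ with constant $L$. Convexity is not assumed, and the gradient may grow superlinearly. For polynomially bounded parameters and a large condition number, the optimal number of queries is
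\[
\big(1+\alpha^{-1}L^{2/s}d^{1-2/s}\big)\,d^{o(1)}.
\]
The optimal dependence on the dimension is thus $d^{1/3}$ for a Lipschitz Hessian and $d^{1/2}$ for a Lipschitz third derivative. The upper bound is attained by a Hessian-based algorithm whose cost depends only logarithmically on the condition number. The lower bound holds for all randomised algorithms, for oracles of any fixed order, and from a warm start. It is proved by hiding a two-dimensional signal under a smooth Gaussian random field, which makes exact queries as uninformative as noisy ones.
\end{abstract}

\section{Introduction}

Many computations in Bayesian inference and statistical physics require samples from a probability measure
\[
\pi(dx)=e^{-U(x)}\,dx\Big/\int_{\R^d}e^{-U(y)}\,dy
\]
in a high dimension $d$, where one can evaluate $U$ and its derivatives but not the integral. The classical approach is to discretise the Langevin equation $dx_t=-\nabla U(x_t)\,dt+\sqrt2\,dw_t$. The Euler scheme uses only $\nabla U$. The Ozaki-type schemes of \cite{Dal,DK} add the Hessian. The algorithm HOLA of Sabanis and Zhang \cite{SZ} also uses the third derivative. For strongly convex $U$ with a locally $\beta$-H\"older third derivative, it has order $1+\beta/2$ in Wasserstein distance, even when $\nabla U$ is superlinear.

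Behind these schemes lies a question that no single scheme can answer: \emph{how fast can one sample when higher derivatives are available?} In optimisation the corresponding question has sharp answers \cite{NP,ASS,CDHS}. For sampling, the first order case was recently settled under a log-Sobolev inequality. If $\nabla U$ is globally Lipschitz and $\kappa$ is the condition number, then $\kappa(\kappa d)^{o(1)}$ gradients suffice \cite{OAI,Guo} and order $\kappa$ are necessary \cite{ZS}. This article settles the second and third order cases, with matching upper and lower bounds.

The algorithm is a version of the proximal sampler \cite{LST,CCSW}. It has a step size $\eta>0$ and a scale $D\ge d$. Fix a smooth $\psi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,24^2]$ and to $0$ on $[48^2,\infty)$. Given $X_n=x$, draw $y=x+\sqrt\eta Z_{n+1}$ with $Z_{n+1}$ standard Gaussian, and form
\begin{equation}\label{eq:Q}
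Q=\nabla^2U(x)+\eta^{-1}\I,\qquad b=Q^{-1/2}\big(\nabla U(x)+\eta^{-1}(x-y)\big).
\end{equation}
Writing $h=Q^{-1/2}u$ for $u\in\R^d$, define
\begin{align}
e_x(u)&=U(x+h)-U(x)-\nabla U(x)\cdot h-\tfrac12\nabla^2U(x)[h,h],\nonumber\\
V_{x,y}(u)&=b\cdot u+\tfrac12|u|^2+\psi(|u|^2/D)\,e_x(u).\label{eq:V}
\end{align}
The next iterate is
\begin{equation}\label{eq:alg}
X_{n+1}=x+Q^{-1/2}\hat u,
\end{equation}
where $\hat u$ is an approximate sample from the density proportional to $e^{-V_{x,y}}$, produced by the first order method of \cite{Guo}. If $Q$ is not positive definite, or if $|b|>10\sqrt D$, one sets $X_{n+1}=x$.

The exponent in the abstract has a simple origin. One step moves the chain a distance of order $\sqrt{\eta d}$. Over this distance the Taylor approximation of the Hessian has error $L(\eta d)^{(s-2)/2}$. The error is of the size of the regularisation $\eta^{-1}$ when $\eta^{-1}\approx L^{2/s}d^{1-2/s}$. Theorem \ref{thm:upper} shows that this step size can be used even if the Hessian and the third derivative are very large. Theorem \ref{thm:lower}, the main result, shows that no algorithm does essentially better.

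Section \ref{sec:main} states the assumptions and results, and Section \ref{sec:related} compares them with earlier work. Theorem \ref{thm:upper} is proved in Section \ref{sec:upper}, which ends with an example. Theorem \ref{thm:lower} and Corollary \ref{cor} are proved in Section \ref{sec:lower}. Three auxiliary proofs are in the appendices.

The following notation is used. The Euclidean norm is $|\cdot|$, and $|h|_Q=(h\cdot Qh)^{1/2}$. The $j$-th derivative $\nabla^jU(x)$ is a symmetric $j$-linear form. For such a form, $|T|$ is the supremum of $|T[v_1,\dots,v_j]|$ over unit vectors. By a theorem of Banach \cite{Ban}, in any Euclidean space the supremum is unchanged if one requires $v_1=\dots=v_j$. The closed ball with centre $x$ and radius $r$ is $\B(x,r)$. We write $\mu(f)=\int f\,d\mu$, $\Ent_\mu(f)=\mu(f\log f)-\mu(f)\log\mu(f)$ and $\TV(\mu,\nu)=\sup_E|\mu(E)-\nu(E)|$, and $\KL(\mu|\nu)$ is the Kullback--Leibler divergence.

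\section{Main results}\label{sec:main}

Let $d\ge2$ and $s=p+\beta$, with $p\in\{2,3\}$ and $\beta\in(0,1]$. Denote by $m$ the mean of $\pi$. The assumptions are as follows.
\begin{enumerate}[label=\textbf{H\arabic*}]
\item\label{h1} There is $\alpha>0$ such that $\Ent_\pi(f^2)\le(2/\alpha)\,\pi(|\nabla f|^2)$ for all smooth $f$.
\item\label{h2} $U\in C^p(\R^d)$ and $|\nabla^pU(x)-\nabla^pU(y)|\le L|x-y|^\beta$ for all $x,y$.
\item\label{h3} There is $\kappa\ge1$ such that $|\nabla^2U(x)|\le\alpha\kappa(1+\alpha|x-m|^2)$ for all $x$.
\item\label{h4} The algorithm receives one sample $X_0$ from a law $\mu_0\le e^{\Delta}\pi$.
\end{enumerate}
Under \ref{h2} the Hessian grows at most quadratically, so \ref{h3} only names a constant. The numbers $\alpha,L,s,\kappa,\Delta$ are known to the algorithm, but $m$ is not.

\begin{remark}\label{rem:start}
One should think of $\Delta$ as being of order $d$, up to logarithms. For example, let $U$ be $1$-strongly convex with minimiser $x^*$, so that $\alpha=1$ and $|x^*-m|^2\le d$. On the ball $\B(x^*,(4\kappa d)^{-1/2})$ one has $U\le U(x^*)+1/2$, so the density of $\pi$ is at least $e^{-1/2}(2\pi)^{-d/2}$ there. The uniform law on this ball has density at most $(d\sqrt\kappa)^d$, and it satisfies \ref{h4} with $\Delta=d\log(4\kappa d)$.
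\end{remark}

A \emph{query of order $q$} at a point $x$ returns the exact values $U(x),\nabla U(x),\dots,\nabla^qU(x)$. Algorithms may be randomised and adaptive, and computation between queries is not counted. The quantity that governs the complexity is
\[
\lambda_*=1+\alpha^{-1}L^{2/s}(d+\Delta)^{1-2/s}.
\]

\begin{theorem}\label{thm:upper}
Assume \ref{h1}--\ref{h4}. Let $\varepsilon\in(0,1/4]$, $\omega>0$ and $\Theta=\log\big(\kappa(1+L\alpha^{-s/2})(d+\Delta)/\varepsilon\big)$. The parameters of the algorithm \eqref{eq:alg} can be chosen so that $\TV(\mathrm{Law}(X_N),\pi)\le\varepsilon$ for some
\[
N\le C\lambda_*\Theta^{3/2}.
\]
The algorithm evaluates $N$ Hessians, and it evaluates $U$ and $\nabla U$ at most
\[
C_\omega\,\lambda_*\,\Theta^2\big(\lambda_*(d+\Delta)/\varepsilon\big)^{\omega}
\]
times. Here $C$ is an absolute constant and $C_\omega$ depends only on $\omega$.
\end{theorem}

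\begin{theorem}\label{thm:lower}
Fix integers $q\ge2$ and $A\ge1$. Let $d$ be sufficiently large, and let $(\log d)^4\le\lambda\le d^A$. Suppose that an algorithm makes at most $N$ queries of order $q$. Suppose also that its output is within total variation distance $1/4$ of $\pi$ whenever \ref{h1} holds with $\alpha=1$, \ref{h4} holds with $\Delta=20$, and $U\in C^q(\R^d)$ satisfies
\begin{equation}\label{eq:class}
\sup_x|\nabla^jU(x)|\le\lambda^{j/2}d^{1-j/2},\qquad j=2,\dots,q.
\end{equation}
Then $N\ge\lambda/(\log d)^{2q+8}$.
\end{theorem}

\begin{corollary}\label{cor}
Fix $s\in(2,4]$ and $A\ge1$. Let $20\le\Delta\le d(\log d)^A$ and $\kappa\le d^A$. Denote by $\mathcal Q$ the least number of queries of order $p$ that guarantees total variation error at most $1/4$ under \ref{h1}--\ref{h4}. The following hold as $d\to\infty$, uniformly in the remaining parameters.
\begin{enumerate}[label=(\roman*)]
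\item If $\kappa\ge\lambda_*$, then $1+\mathcal Q=\lambda_*\,d^{o(1)}$.
\item If \ref{h3} is strengthened to $\sup_x|\nabla^2U(x)|\le\alpha\kappa$, then $1+\mathcal Q=\min\{\kappa,\lambda_*\}\,d^{o(1)}$.
\end{enumerate}
\end{corollary}

For $\alpha=L=1$ and large $\kappa$, the complexity is therefore $d^{1/3+o(1)}$ when the Hessian is Lipschitz. When the third derivative is $\beta$-H\"older, which is the order of smoothness used by HOLA, it is $d^{(1+\beta)/(3+\beta)+o(1)}$.

\begin{remark}
Bounds on further derivatives do not remove the dimension dependence. For $\lambda=d^{1/3}$, condition \eqref{eq:class} gives $|\nabla^jU|\le1$ for all $3\le j\le q$. Thus $d^{1/3-o(1)}$ queries are needed even if all these derivatives are bounded by one and are returned by the oracle.
\end{remark}

\begin{remark}
The proof of Theorem \ref{thm:upper} uses \ref{h2} and \ref{h3} only on the ball $\B(m,5\sqrt{D/\alpha})$, where $D$ is any number satisfying \eqref{eq:D} below. It therefore also covers locally H\"older potentials of polynomial growth, as in \cite{SZ}, provided \ref{h1} holds. One takes for $L$ and $\kappa$ the constants on that ball.
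\end{remark}

\section{Related work and discussion}\label{sec:related}

\textbf{Higher order schemes.} After \cite{Dal,DK,SZ}, higher smoothness was exploited by stochastic Runge--Kutta methods \cite{LWME}, by third order Langevin dynamics \cite{Mou}, by a non-convex version of HOLA \cite{NZ}, and by Hamiltonian Monte Carlo \cite{ZAC}. These works give upper bounds for particular algorithms, and the bounds grow at least polynomially with the size of the Hessian. In Theorem \ref{thm:upper} that size enters only through a logarithm. Gradients alone cannot achieve this, since Gaussian targets, for which $L=0$, need a power of $\kappa$ gradient queries in high dimension \cite{CDLLN}. The third derivative, on the other hand, is never evaluated by \eqref{eq:alg}, although its regularity is used.

\medskip\noindent
\textbf{Ingredients of the upper bound.} The proximal sampler is due to \cite{LST}, and its convergence under \ref{h1} to \cite{CCSW}. The subpolynomial first order sampler was found in \cite{OAI}, and it is used here as a black box in the form given in \cite{Guo}. The new step is Lemma \ref{lem:ellipsoid}, which shows that the Hessian is stable on a large ellipsoid around a typical point. For convex functions, Nesterov \cite{Nes} controls the third derivative by the second and the fourth. Here convexity is replaced by the fact that $U$ cannot drop much below its value at a typical point.

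\medskip\noindent
\textbf{Lower bounds.} The closest result is the first order bound $\Omega(\kappa)$ of Zhou and Suzuki \cite{ZS} under \ref{h1}. In the normalisation $\alpha=1$, their perturbation varies over distances of about $\kappa^{-1/2}$. Its third derivative is then about $\kappa^{3/2}$, so it yields no power of $d$ for fixed $L$. The potentials constructed below vary only over distances of about $\sqrt{d/\kappa}$, and their $j$-th derivatives are smaller by a factor $d^{j/2-1}$. By Theorem \ref{thm:upper}, this gain is essentially the largest possible for $j=3,4$. We know of no earlier sharp lower bound for sampling with higher order oracles under a functional inequality.

Several tools in the proof are borrowed. Gaussian random potentials with cut-offs and a concentrated normalising constant, and the treatment of a warm start by planting, appear in the log-concave lower bound of \cite{ZS}. The second moment and planting methods come from the study of disordered systems \cite{ALR,ACO}. Reductions from sampling to testing with noisy gradients appear in \cite{CBL}, hidden wells in \cite{CGLL}, and the two-scale log-Sobolev argument in \cite{Lel}. The new device is a smooth random field that turns an exact oracle of any order into a noisy one. It relies on the kernel of Lemma \ref{lem:kernel}, whose compact support limits what a query can reveal and whose derivative bounds do not depend on $d$.

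\medskip\noindent
\textbf{Comparison with optimisation.} Condition \ref{h1} is the usual analogue of the Polyak--\L{}ojasiewicz inequality, and at first order both problems have complexity about $\kappa$. At second order the analogy fails. With a Lipschitz Hessian and an initial gap of order $d$, cubic regularisation reaches a gap of order one in $O(1+L^{1/2}d^{1/4}\alpha^{-3/4})$ steps \cite{NP}. Sampling needs the $4/3$-th power of this number.

\medskip\noindent
\textbf{What is not proved.} The hard potentials are not convex. Theorem \ref{thm:upper} applies to strongly convex $U$, but we do not claim that it is optimal for that smaller class. For $s>4$, Theorem \ref{thm:lower} still gives the lower bound $L^{2/s}d^{1-2/s-o(1)}$, but we have no matching algorithm. Finally, all results count queries and not arithmetic operations.

\section{Upper bound}\label{sec:upper}

Replacing $U(x)$ by $U(x/\sqrt\alpha)$ replaces $\alpha$ by $1$ and $L$ by $L\alpha^{-s/2}$, and leaves $\kappa$ and $\Delta$ unchanged. So let $\alpha=1$. The algorithm is unaffected by adding a constant to $U$, so assume also that $\int e^{-U}=1$.

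The ideal proximal sampler is the Markov kernel $R$ that moves from $x$ to $y=x+\sqrt\eta Z$, and then to a sample from
\[
\pi_y(dx')\propto\exp\big(-U(x')-|x'-y|^2/(2\eta)\big)\,dx'.
\]
It leaves $\pi$ invariant. Two known results will be used.

\begin{prop}[{\cite[Theorem 3]{CCSW}}]\label{prop:prox}
Under \ref{h1}, $\KL(\mu R^n|\pi)\le(1+\alpha\eta)^{-2n}\KL(\mu|\pi)$ for all $\eta>0$, $n\in\mathbb N$ and all laws $\mu$.
\end{prop}

\begin{prop}[{special case of \cite[Theorem 1]{Guo}}]\label{prop:guo}
For every $\omega>0$ there is $C_\omega$ with the following property. Let $V\in C^2(\R^d)$, $d\ge2$, be such that the law proportional to $e^{-V}$ satisfies a log-Sobolev inequality with constant $\alpha'$, and $\sup|\nabla^2V|\le\alpha'\kappa'$. Given $u_0\in\R^d$ and $\delta\in(0,1/4)$, one can sample from this law within total variation distance $\delta$ using at most
\[
C_\omega\kappa'\big(d+\kappa'+\delta^{-1}+|\nabla V(u_0)|^2/(\alpha'\kappa')\big)^\omega
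\]
evaluations of $\nabla V$.
\end{prop}

Let $K\ge5000$ be an absolute constant, to be fixed in Lemma \ref{lem:V}. Set $D=C_1(\Delta+d\Theta)$ and
\[
\lambda=\max\{1,L^{2/s}D^{1-2/s}\},\quad \eta=\frac1{K\lambda},\quad
N=\Big\lceil\frac2\eta\log\frac{1+\Delta}{\varepsilon}\Big\rceil,\quad \delta=\frac{\varepsilon}{4N}.
\]
One has $\log D\le\log C_1+2\Theta$ and $N\le3K(1+L)D\Theta$. Hence a large absolute constant $C_1$ ensures that
\begin{equation}\label{eq:D}
D\ge\Delta+\log(28N/\varepsilon)+d\log(26\kappa D).
\end{equation}
The radius $r=\sqrt{D/\lambda}$ satisfies $r\le\sqrt D$ and $Lr^{s-2}\le\lambda$.

\subsection{Bounds at typical points}

Define $G=\{x:\ |x-m|\le3\sqrt D,\ U(x)\le2D\}$.

\begin{lemma}\label{lem:bulk}
Assume \ref{h1} and \ref{h3}. Then $\pi(G^c)\le2e^{-D}$, and $U\ge-D$ on $\B(m,4\sqrt D)$.
\end{lemma}
\begin{proof}
By \ref{h1}, $\pi(|x-m|^2)\le d$, and Herbst's inequality \cite[Proposition 5.4.1]{BGL} gives $\pi(|x-m|>\sqrt d+\sqrt{2D})\le e^{-D}$. Put $\Gamma=26\kappa D$, so that $\Gamma^d\le e^D$ by \eqref{eq:D}. The part of $\B(m,3\sqrt D)$ on which $U>2D$ has measure at most $e^{-2D}(6\sqrt D)^d\le e^{-D}$. This proves the first claim.

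Let $|x-m|\le4\sqrt D$. By \ref{h3}, $|\nabla^2U|\le\Gamma$ on $\B(x,\Gamma^{-1/2})$, so the average of $U$ over this ball is at most $U(x)+1/2$. The ball contains a cube of side $2(d\Gamma)^{-1/2}$. Jensen's inequality yields
\[
1\ge e^{-U(x)-1/2}\,2^d(d\Gamma)^{-d/2}\ge e^{-U(x)}\Gamma^{-d}\ge e^{-U(x)-D}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:ellipsoid}
Assume \ref{h1}--\ref{h3}. Let $x\in G$ and let $Q$ be given by \eqref{eq:Q}. Then:
\begin{enumerate}[label=(\roman*)]
\item $Q\succeq(2\eta)^{-1}\I$ and $|Q^{-1/2}\nabla U(x)|\le5\sqrt D$;
\item $\big|Q^{-1/2}\big(\nabla^2U(x+h)-\nabla^2U(x)\big)Q^{-1/2}\big|\le817/\sqrt K$ whenever $|h|_Q\le48\sqrt D$;
\item if $x'\in G$ and $|x'-x|\le6\sqrt{\eta D}$, then $|x'-x|_Q\le24\sqrt D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $g=\nabla U(x)$ and $H=\nabla^2U(x)$. Let $T=\nabla^3U(x)$ if $p=3$, and $T=0$ if $p=2$. Set
\[
P(h)=g\cdot h+\tfrac12H[h,h]+\tfrac16T[h,h,h].
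\]
For $|h|\le r$, assumption \ref{h2} gives
\begin{equation}\label{eq:rem}
|\nabla^2U(x+h)-H-T[h,\cdot,\cdot]|\le Lr^{s-2}\le\lambda,
\end{equation}
and therefore $|U(x+h)-U(x)-P(h)|\le\lambda r^2/2=D/2$. By Lemma \ref{lem:bulk}, $U(x+h)-U(x)\ge-3D$. Hence
\begin{equation}\label{eq:P}
P(h)\ge-4D\qquad\text{for }|h|\le r.
\end{equation}
Adding \eqref{eq:P} for $h$ and $-h$, with $|h|=r$, shows that $H\succeq-8\lambda\I$. Thus $Q\succeq(K\lambda/2)\I=(2\eta)^{-1}\I$. In particular, $|h|\le r$ whenever $|h|_Q\le r_1:=\sqrt{KD/2}$, and $r_1\ge48\sqrt D$.

Let $o(h)=g\cdot h+T[h,h,h]/6$ be the odd part of $P$. By \eqref{eq:P} and $H\preceq Q$, one has $|o(h)|\le4D+|h|_Q^2/2$ for $|h|\le r$. The identities $3g\cdot h=8o(h/2)-o(h)$ and $T[h,h,h]=8o(h)-16o(h/2)$ now give
\begin{equation}\label{eq:gT}
|g\cdot h|\le12D+\tfrac12|h|_Q^2,\qquad |T[h,h,h]|\le96D+6|h|_Q^2\qquad\text{for }|h|\le r.
\end{equation}
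Taking $|h|_Q=4\sqrt D$ in the first inequality completes the proof of (i).

Taking $|h|_Q=r_1$ in the second shows that the norm of $T$, for the Euclidean structure $|\cdot|_Q$, is at most $12/r_1\le17/\sqrt{KD}$. By \eqref{eq:rem}, the left-hand side in (ii) is then at most $48\cdot17/\sqrt K+2/K\le817/\sqrt K$.

For (iii), let $h=x'-x$, so that $|h|\le6r/\sqrt K\le r/4$. Applying \eqref{eq:gT} to $4h$ gives $|T[h,h,h]|/6\le(D+|h|_Q^2)/4$. Also $H[h,h]=|h|_Q^2-|h|^2/\eta\ge|h|_Q^2-36D$. Finally $P(h)\le4D$, because $U(x')-U(x)\le3D$. With $t=|h|_Q/\sqrt D$, these facts and (i) yield
\[
4\ge-5t+\tfrac14t^2-18-\tfrac14,
\]
which forces $t\le24$.
\end{proof}

Call a pair $(x,y)$ \emph{regular} if $x\in G$ and $|x-y|\le3\sqrt{\eta D}$.

\begin{lemma}\label{lem:V}
Assume \ref{h1}--\ref{h3}. If the absolute constant $K$ is large enough, then every regular pair satisfies $|b|\le10\sqrt D$ and $\frac23\I\preceq\nabla^2V_{x,y}\preceq\frac43\I$ on $\R^d$. Moreover, if $u$ has density proportional to $e^{-V_{x,y}}$, the law $\tilde\pi_{x,y}$ of $x+Q^{-1/2}u$ satisfies
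\[
\TV(\tilde\pi_{x,y},\pi_y)\le e^{-D}+\pi_y\big(\{x':|x'-x|_Q>24\sqrt D\}\big).
\]
\end{lemma}
\begin{proof}
Lemma \ref{lem:ellipsoid}(i) gives $|b|\le(5+3\sqrt2)\sqrt D\le10\sqrt D$. The function $e_x$ and its gradient vanish at $0$. By Lemma \ref{lem:ellipsoid}(ii), it follows that $|\nabla^je_x(u)|\le817K^{-1/2}|u|^{2-j}$ for $j=0,1,2$ and $|u|\le48\sqrt D$. The $j$-th derivative of $u\mapsto\psi(|u|^2/D)$ is bounded by $CD^{-j/2}$. So the last term of \eqref{eq:V} has Hessian of norm at most $C/\sqrt K$, with $C$ absolute. Fix $K$ so that this is at most $1/3$.

Since $\nabla V_{x,y}(0)=b$, the minimiser $u^*$ satisfies $|u^*|\le15\sqrt D$. Strong convexity gives $\E|u-u^*|^2\le3d/2$, and hence $\PP(|u-u^*|>\sqrt{3d/2}+\sqrt{3D})\le e^{-D}$. Therefore $\PP(|u|>24\sqrt D)\le e^{-D}$.

On the ellipsoid $\mathcal E=\{x':|x'-x|_Q\le24\sqrt D\}$ the cut-off equals one, so the densities of $\tilde\pi_{x,y}$ and $\pi_y$ are proportional there. The distance between two such laws is at most $\tilde\pi_{x,y}(\mathcal E^c)+\pi_y(\mathcal E^c)$.
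\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}

In \eqref{eq:alg}, produce $\hat u$ by Proposition \ref{prop:guo} with $\alpha'=2/3$, $\kappa'=2$, $u_0=0$ and accuracy $\delta$. If the pair $(x,y)$ is not regular, the hypotheses of that proposition may fail, so the subroutine is stopped, with $\hat u=0$, if it exceeds its query bound. Let $\hat R$ be the resulting kernel.

Let $(X,Y,X')$ be one step of the ideal chain with $X\sim\pi$. The pairs $(X,Y)$ and $(X',Y)$ have the same law. By Lemma \ref{lem:bulk} and Gaussian concentration, each fails to be regular with probability at most $3e^{-D}$. Let $f(x)$ be the probability, given $X=x$, that at least one of them is not regular. Then $\pi(f)\le6e^{-D}$. If both pairs are regular, Lemma \ref{lem:ellipsoid}(iii) gives $|X'-X|_Q\le24\sqrt D$. Lemma \ref{lem:V} therefore implies
\[
\TV\big(\hat R(x,\cdot),R(x,\cdot)\big)\le\delta+e^{-D}+f(x).
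\]
Since $\pi R=\pi$, one has $\mu_0R^n\le e^\Delta\pi$ for every $n$. Replacing $R$ by $\hat R$ one step at a time, and using \eqref{eq:D}, one obtains
\[
\TV(\mu_0\hat R^N,\mu_0R^N)\le\sum_{n=0}^{N-1}\int\TV\big(\hat R(x,\cdot),R(x,\cdot)\big)\,\mu_0R^n(dx)\le N(\delta+7e^{\Delta-D})\le\frac\varepsilon2.
\]
By Proposition \ref{prop:prox}, $\KL(\mu_0R^N|\pi)\le e^{-\eta N}\Delta\le\varepsilon^2/4$. Pinsker's inequality gives $\TV(\mu_0R^N,\pi)\le\varepsilon/2$, and the error bound follows.

It remains to count queries. Since $D\le C_1(d+\Delta)\Theta$ and $1-2/s\le1/2$, one has $N\le C\lambda_*\Theta^{3/2}$. Each step uses one Hessian. Each evaluation of $\nabla V_{x,y}$ uses one evaluation of $U$ and $\nabla U$, and there are at most $C_\omega(ND/\varepsilon)^\omega$ of these per step. One may assume $\omega\le1/5$, and then the stated total follows from $ND\le C\lambda_*(d+\Delta)\Theta^{5/2}$. \qed

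\subsection{Example: logistic regression}

Given data $(a_i,y_i)\in\R^d\times\{0,1\}$, $i\le n$, and a Gaussian prior of precision $\alpha$, the potential is
\[
U(x)=\frac\alpha2|x|^2+\sum_{i=1}^n\big(\log(1+e^{a_i\cdot x})-y_i\,a_i\cdot x\big).
\]
Suppose that $n^{-1}\sum_i(a_i\cdot v)^4\le1$ for every unit vector $v$. Then $|\nabla^2U|\le\alpha+n/4$, and Proposition \ref{prop:guo} gives a cost of about $1+n/\alpha$. The fourth derivative of $t\mapsto\log(1+e^t)$ is bounded by $1/8$, so \ref{h2} holds with $s=4$ and $L=n/8$. Starting as in Remark \ref{rem:start}, Theorem \ref{thm:upper} gives a cost of about $1+\sqrt{nd}/\alpha$. Both counts omit subpolynomial factors.

\section{Lower bound}\label{sec:lower}

In this section the constants $C,c>0$ depend only on $q$ and $A$, the dimension is large, and $o(\cdot)$ refers to $d\to\infty$, uniformly in all other quantities. Set
\[
\Lambda=\log d,\qquad\lambda_0=\frac{\lambda}{2\Lambda^3}\in[1,d^A],\qquad\rho=\sqrt{d/\lambda_0},\qquad\ell=\frac\rho\Lambda,\qquad a=\frac{\sqrt d}{\Lambda^{q+2}}.
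\]
Points of $\R^d$ are written $w=(y,z)\in\R^2\times\R^{d-2}$. Let $\gamma$ be the standard Gaussian law on $\R^2$, and let $\gamma'$ be the centred Gaussian law on $\R^{d-2}$ with covariance $\lambda_0^{-1}\I$. Under $\gamma'$ the norm $|z|$ is close to $\rho$.

Fix a smooth $\chi_0:[0,\infty)\to[0,1]$ equal to $1$ on $[0,4]$ and to $0$ on $[9,\infty)$. Let $\tau=\max\{\rho,\rho_0\}$, where the absolute constant $\rho_0\ge3$ is fixed in Lemma \ref{lem:signal}. Define
\[
\chi_1(y)=\chi_0(|y|^2/\tau^2),\qquad\chi(w)=\chi_1(y)\,\chi_0(|z|^2/\rho^2).
\]
Then $|\nabla^j\chi|\le C\rho^{-j}$ for $j\le q$.

The hard targets perturb $\gamma\otimes\gamma'$ by two terms. The first is a signal, depending on $y$, of root mean square size $O(\rho)$. It determines where the mass of the target lies. The second is a random field of size $a$. The field averages out when $z$ is integrated, but it is present in every query. As a result, about $a^2/\rho^2$ queries are needed to find the signal.

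\subsection{The random field}

Let $\B_d=\B(0,\sqrt d)$ and $k=q+2$. Define
\[
\varphi(u)=c_d\,(1-|u|^2/d)_+^k,
\]
where $c_d>0$ is chosen so that $\int\varphi^2=1$.

\begin{lemma}\label{lem:kernel}
The kernel $\varphi\in C^{q+1}(\R^d)$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\vol(\B_d)\le C(\int\varphi)^2$.
\item $\|\nabla^j\varphi[v_1,\dots,v_j]\|_{L^2}\le C$ for $j\le q+1$ and all unit vectors $v_1,\dots,v_j$.
\item $0\le(\varphi*\varphi)(u)\le\min\{1,2e^{-|u|^2/16}\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
See Appendix \ref{app:kernel}.
\end{proof}

Let $W$ be Gaussian white noise on $\R^d$. Tile $\R^d$ by congruent closed cubes $J$ of diameter $d^{-1/2}$, and set
\[
\xi_J(u)=\int_J\varphi(u-v)\,W(dv),\qquad\xi=\sum_J\xi_J.
\]
The fields $\xi_J$ are independent. By Kolmogorov's criterion, each has a $C^q$ version that vanishes outside $J+\B_d$, so the sum is locally finite. The field $\xi$ is centred and stationary, with covariance $\varphi*\varphi$ and variance one. Define
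\[
M(w)=a\chi(w)\,\xi(w/\ell)+\tfrac12a^2\chi(w)^2,\qquad\Phi(y)=\int e^{-M(y,z)}\,\gamma'(dz).
\]
The second term of $M$ ensures that $\E e^{-M(w)}=1$, and hence that $\E\Phi(y)=1$.

\begin{lemma}\label{lem:mask}
The quantity $\sup_y\mathrm{Var}\,\Phi(y)$ tends to zero faster than any power of $d$. Moreover, there is an event $\Omega$ of probability $1-o(1)$ on which
\[
\sup_w|\nabla^jM(w)|\le C\Lambda^{-1}d\rho^{-j}\quad(0\le j\le q),\qquad\sup_y|\log\Phi(y)|\le3/d.
\]
\end{lemma}
\begin{proof}
Let $z,z'$ be independent with law $\gamma'$. The Gaussian moment formula gives
\[
\E\Phi(y)^2=\E_{z,z'}\exp\Big(a^2\chi(y,z)\chi(y,z')\,(\varphi*\varphi)\big((0,z-z')/\ell\big)\Big).
\]
If $|z-z'|\ge\rho/2$, the exponent is at most $2de^{-\Lambda^2/64}$ by Lemma \ref{lem:kernel}(iii). Otherwise it is at most $a^2=o(d)$. The latter case means that a chi-square variable with $d-2$ degrees of freedom is below $d/8$, which has probability at most $e^{-d/4}$. This proves the first claim.

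Fix $j\le q$. Consider the Gaussian process $\nabla^j\xi(u)[v,\dots,v]$, where $|v|=1$ and $u$ ranges over a ball of radius $d^C$ containing $\ell^{-1}\mathrm{supp}\,\chi$. By Lemma \ref{lem:kernel}(ii), its variance is at most $C$ and its canonical distance is at most $C(|u-u'|+|v-v'|)$. Its covering numbers at scale $t\le C$ are thus at most $(d^C/t)^{2d}$. Dudley's inequality \cite[Theorem 8.1.3]{Ver} bounds the expected supremum of its absolute value by $C\sqrt{d\Lambda}$. By Markov's inequality, with probability $1-o(1)$ one has $|\nabla^j\xi|\le\Lambda\sqrt d$ on this ball for all $j\le q$. On $\mathrm{supp}\,\chi$, the $j$-th derivative of $a\xi(\cdot/\ell)$ is then bounded by
\[
a\Lambda\sqrt d\,\ell^{-j}=\Lambda^{j-q-1}d\rho^{-j}\le\Lambda^{-1}d\rho^{-j}.
\]
Leibniz's rule and $a^2\le d/\Lambda$ give the bounds on $\nabla^jM$.

On the same event, $\log\Phi$ is Lipschitz with constant $d/\rho\le d^{A+1}$, and $\Phi=1$ outside $\B(0,3\tau)$. Take a $d^{-A-2}$-net of this disc with at most $d^C$ points. By the first claim and Chebyshev's inequality, $|\Phi-1|\le1/d$ on the whole net with probability $1-o(1)$. The last bound follows.
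\end{proof}

\subsection{The signals}

Let $\zeta\in\R^2$ consist of the first two coordinates of a random vector with density $\varphi/\int\varphi$. It is symmetric and $\E|\zeta|^2\le2$. To a function $h_\theta:\R^2\to\R$, associate the signal and the planar law
\[
S_\theta(y)=\E\,h_\theta(y+\ell\zeta),\qquad\nu_\theta(dy)\propto e^{\chi_1(y)S_\theta(y)}\,\gamma(dy).
\]

\begin{lemma}\label{lem:signal}
There exist a random parameter $\theta$, functions $h_\theta$ and sets $E_\theta\subset\R^2$ with the following properties. Here $\PP_\theta$ and $\E_\theta$ refer to the law of $\theta$.
\begin{enumerate}[label=(\roman*)]
\item $\nu_\theta(E_\theta)\ge0.98$ for every $\theta$, and $\PP_\theta(y\in E_\theta)\le1/2$ for every $y$.
\item $\nu_\theta$ satisfies a log-Sobolev inequality with constant $c\Lambda^{-2}$.
\item $|\nabla^j(\chi S_\theta)|\le\Lambda^{-1}d\rho^{-j}$ on $\R^d$ for $0\le j\le q$.
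\item $S_\theta\ge-5$ on the unit disc, and $\gamma(e^{\chi_1S_\theta})\le2e^{25/2}$.
\item $\E_\theta\,h_\theta(y+\ell v)^2\le C\rho^2(1+|v|^2)$ for $|y|\le3\tau$ and $v\in\R^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Case $\rho\ge\rho_0$: a hidden tilt.} Here $\tau=\rho$. Let $\theta=\pm(5,0)$ with equal probabilities, $h_\theta(y)=\theta\cdot y$ and $E_\theta=\{y:\theta\cdot y>0\}$. Then $S_\theta=h_\theta$. Property (v) is immediate, and (iii) follows from $|\nabla^j(\chi S_\theta)|\le C\rho^{1-j}$ and $\rho\le\sqrt d$.

Choose $\rho_0$ so large that $|\nabla^2(\chi_1S_\theta)|\le1/2$. Then $F(y)=|y|^2/2-\chi_1(y)S_\theta(y)$ is $\frac12$-strongly convex, which gives (ii). Its minimiser is $\theta$, and
\[
\tfrac14|y-\theta|^2\le F(y)+\tfrac{25}2\le\tfrac34|y-\theta|^2.
\]
Integration gives (iv). It also gives $\nu_\theta(|y-\theta|\ge5)\le3e^{-25/4}<0.02$, which proves (i).

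\emph{Case $\rho<\rho_0$: a hidden well.} Here $\tau=\rho_0$ and $d^{-C}\le\ell\le\rho_0/\Lambda$. Let $\theta$ be uniform on the unit disc, $E_\theta=\B(\theta,1/2)$ and $h_\theta=t_\theta\mathbf 1_{\B(\theta,3\ell)}$. The depth $t_\theta>0$ is determined by $\gamma(e^{\chi_1S_\theta})=100$, so (iv) holds. On $\B(\theta,\ell)$ one has $S_\theta\ge t_\theta\PP(|\zeta|\le2)\ge t_\theta/2$. Hence $c\ell^2e^{t_\theta/2}\le100$, and $t_\theta\le C\Lambda$.

Outside $E_\theta$ one has $S_\theta\le t_\theta\PP(\ell|\zeta|\ge1/4)\le32t_\theta\ell^2=o(1)$. Thus $\nu_\theta(E_\theta^c)\le e^{o(1)}/100$. Also $\PP_\theta(y\in E_\theta)\le1/4$, so (i) holds. For every $y'\in\R^2$, $\E_\theta h_\theta(y')^2\le C\Lambda^2\ell^2=C\rho^2$, which is (v). Differentiating the kernel, and using the Cauchy--Schwarz inequality and Lemma \ref{lem:kernel}, one finds
\[
|\nabla^jS_\theta|\le Ct_\theta\,\ell^{-j}\,\vol(\B_d)^{1/2}\Big/\int\varphi\ \le\ C\Lambda^{j+1}\rho^{-j}.
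\]
This gives (iii). Property (ii) is where the choice of two dimensions matters. It is proved in Appendix \ref{app:well}.
\end{proof}

\subsection{The hard potentials}

Take $\theta$ independent of $W$, and define
\[
U_\theta(w)=\tfrac12|y|^2+\tfrac12\lambda_0|z|^2+M(w)-\chi(w)S_\theta(y),\qquad\pi_\theta\propto e^{-U_\theta}.
\]
Let $\sigma$ be the law $\gamma\otimes\gamma'$ conditioned on $|y|\le1$. The initial law is
\[
\mu_0=\bar\Phi^{-1}e^{-M}\sigma,\qquad\bar\Phi=\int\Phi(y)\,\sigma(dw).
\]
It depends on the field, but not on $\theta$.

\begin{prop}\label{prop:hard}
On the event $\Omega$, the following hold for every $\theta$.
\begin{enumerate}[label=(\roman*)]
\item $|\nabla^jU_\theta|\le2\lambda_0^{j/2}d^{1-j/2}$ for $2\le j\le q$.
\item $\pi_\theta(y\in E_\theta)\ge0.97$ and $\mu_0\le e^{20}\pi_\theta$.
\item $\pi_\theta$ satisfies \ref{h1} with $\alpha=\Lambda^{-3}$.
\end{enumerate}
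\end{prop}
\begin{proof}
Since $d\rho^{-j}=\lambda_0^{j/2}d^{1-j/2}$, Lemmas \ref{lem:mask} and \ref{lem:signal}(iii) give (i). They also give $|M|+|\chi_1S_\theta|=o(d)$ and
\begin{equation}\label{eq:blocks}
\nabla_z^2U_\theta\succeq\tfrac12\lambda_0\I,\qquad|\nabla_z\nabla_yU_\theta|\le\tfrac12\lambda_0.
\end{equation}
For $|z|\le2\rho$ one has $\chi(y,z)=\chi_1(y)$, and $\gamma'(|z|>2\rho)\le e^{-d/2}$. Therefore, uniformly in $y$,
\begin{equation}\label{eq:marg}
\int e^{-M+\chi S_\theta}\,\gamma'(dz)=e^{\chi_1S_\theta}\big(\Phi(y)+O(e^{-d/4})\big)=e^{\chi_1S_\theta+o(1)}.
\end{equation}
So the $y$-marginal of $\pi_\theta$ has density $e^{o(1)}$ with respect to $\nu_\theta$, and $\pi_\theta(y\in E_\theta)\ge0.97$. By \eqref{eq:marg} and Lemma \ref{lem:signal}(iv),
\[
\frac{d\mu_0}{d\pi_\theta}=\mathbf 1_{\{|y|\le1\}}\,e^{-\chi S_\theta}\,\frac{e^{o(1)}\gamma(e^{\chi_1S_\theta})}{\bar\Phi\,\gamma(|y|\le1)}\le\frac{2e^{35/2+o(1)}}{1-e^{-1/2}}\le e^{20}.
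\]
By Lemma \ref{lem:signal}(ii) and the Holley--Stroock principle \cite[Proposition 5.1.6]{BGL}, the $y$-marginal satisfies a log-Sobolev inequality with constant $\alpha_1\ge c\Lambda^{-2}$. Appendix \ref{app:two} shows that, given \eqref{eq:blocks}, $\pi_\theta$ then satisfies \ref{h1} with constant $\alpha_1/(2+2\alpha_1)\ge\Lambda^{-3}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

By Proposition \ref{prop:hard}, on $\Omega$ the rescaled potential $w\mapsto U_\theta(\Lambda^{3/2}w)$ satisfies \eqref{eq:class} and \ref{h1} with $\alpha=1$. Rescaling preserves \ref{h4}. So the algorithm of the theorem yields an algorithm for $U_\theta$, started from $X_0\sim\mu_0$, that makes at most $N$ queries and has error at most $1/4$ on $\Omega$. On any other input it is stopped after $N$ queries. Let $\hat Y$ be the first two coordinates of its output. For every $\theta$,
\begin{equation}\label{eq:success}
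\PP(\hat Y\in E_\theta)\ge\PP(\Omega)\,(0.97-0.25)\ge0.71.
\end{equation}

\emph{Step 1: the initial sample.} The joint law of $(W,X_0)$ is $\bar\Phi^{-1}e^{-M(w)}\,\PP(dW)\,\sigma(dw)$. Replace it by the probability measure $e^{-M(w)}\,\PP(dW)\,\sigma(dw)$. The total variation distance between the two is $\frac12\E|\bar\Phi-1|$, which is $o(1)$ by Lemma \ref{lem:mask}. Under the new measure $X_0$ has law $\sigma$. By the Cameron--Martin theorem, given $X_0=w_0$, the noise $W$ is white noise shifted by the deterministic function $-a\chi(w_0)\varphi(w_0/\ell-\cdot)$. This shift does not involve $\theta$.

Let $\mathsf P^\theta$ be the law of the run on $U_\theta$ under the new measure. Let $\mathsf P^{\circ}$ be the corresponding law when the signal is removed, that is, when $h_\theta$ is replaced by $0$. By \eqref{eq:success}, $\mathsf P^\theta(\hat Y\in E_\theta)\ge0.7$. By Lemma \ref{lem:signal}(i), $\E_\theta\mathsf P^{\circ}(\hat Y\in E_\theta)\le1/2$. The inequalities of Pinsker and Jensen give
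\begin{equation}\label{eq:KLlow}
\E_\theta\,\KL(\mathsf P^{\circ}|\mathsf P^\theta)\ge2\,(0.2)^2.
\end{equation}

\emph{Step 2: the signal is a shift of the noise.} For $v\in\R^d$, put
\[
g_\theta(v)=\frac{h_\theta(\ell v_1,\ell v_2)}{a\int\varphi}.
\]
Then $a\,(\varphi*g_\theta)(w/\ell)=S_\theta(y)$, and consequently
\[
U_\theta(w)=\tfrac12|y|^2+\tfrac12\lambda_0|z|^2+\tfrac12a^2\chi(w)^2+a\chi(w)\sum_J\Xi_J(w/\ell),\qquad\Xi_J=\xi_J-\varphi*(g_\theta\mathbf 1_J).
\]
Given $X_0$, the random functions $\Xi_J$ are independent, both with and without the signal. By the Cameron--Martin theorem and the data processing inequality, the divergence between the two laws of $\Xi_J$ is at most $\frac12\int_Jg_\theta^2$.

\emph{Step 3: the information in a query.} A query outside $\mathrm{supp}\,\chi$ has a known answer. For a query at $w\in\mathrm{supp}\,\chi$, reveal the entire function $\Xi_J$ for every cube $J$ that meets $\B(w/\ell,\sqrt d)$. These functions determine $U_\theta$ in a neighbourhood of $w$, and hence the answer. The revealed cubes lie in the ball $\B_w=\B\big(w/\ell,(1+1/d)\sqrt d\big)$, whose volume is at most $e\,\vol(\B_d)$.

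Condition on $X_0$ and on the internal randomness of the algorithm. The cubes newly revealed by a query are determined by the earlier answers. Their functions $\Xi_J$ are independent of those revealed earlier. If $w_1,w_2,\dots$ are the queries, the chain rule for the divergence therefore gives
\[
\KL(\mathsf P^{\circ}|\mathsf P^\theta)\le\frac12\,\mathsf E^{\circ}\sum_{i\le N}\mathbf 1_{\{w_i\in\mathrm{supp}\,\chi\}}\int_{\B_{w_i}}g_\theta^2.
\]
The expectation $\mathsf E^\circ$ does not depend on $\theta$, so one may average over $\theta$ inside it. Let $\zeta'$ be the first two coordinates of a uniform point of $\B(0,(1+1/d)\sqrt d)$, so that $\E|\zeta'|^2\le3$. For $w=(y,z)\in\mathrm{supp}\,\chi$, Lemmas \ref{lem:kernel}(i) and \ref{lem:signal}(v) give
\[
\E_\theta\int_{\B_w}g_\theta^2=\frac{\vol(\B_w)}{a^2(\int\varphi)^2}\;\E\,\E_\theta\,h_\theta(y+\ell\zeta')^2\le\frac{C\rho^2}{a^2}=\frac{C\Lambda^{2q+4}}{\lambda_0}.
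\]
Together with \eqref{eq:KLlow}, this yields $N\ge c\lambda_0\Lambda^{-2q-4}\ge\lambda\Lambda^{-2q-8}$ for large $d$. \qed

\medskip\noindent
\textbf{Proof of Corollary \ref{cor}.} Rescale so that $\alpha=1$. If $\lambda_*\le\kappa$, then $L\le\lambda_*^{s/2}\le d^{2A}$ and $\Theta=O(\log d)$. As $\omega$ is arbitrary, Theorem \ref{thm:upper} gives $\mathcal Q\le\lambda_*d^{o(1)}$.

In case (ii) one also has $\mathcal Q\le\kappa d^{o(1)}$. Indeed, $\pi(\nabla U)=0$ gives $|\nabla U(x)|\le\kappa(|x-m|+\sqrt d)$. By \ref{h4} and Herbst's inequality, $|X_0-m|\le C\sqrt{d+\Delta}$ with probability at least $7/8$. On this event, Proposition \ref{prop:guo} with $u_0=X_0$ and $\delta=1/8$ uses $\kappa d^{o(1)}$ queries. The run is stopped if it exceeds this bound.

For the lower bounds, let $\lambda=\min\{\kappa,(L/2)^{2/s}d^{1-2/s}\}$. Then $\min\{\kappa,\lambda_*\}\le(1+\lambda)d^{o(1)}$, so one may assume $\lambda\ge(\log d)^4$. If $U$ satisfies \eqref{eq:class} with $q=4$, then $|\nabla^2U|\le\kappa$ and
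\[
|\nabla^pU(x)-\nabla^pU(x')|\le\big(2\sup|\nabla^pU|\big)^{1-\beta}\big(\sup|\nabla^{p+1}U|\,|x-x'|\big)^\beta\le2\lambda^{s/2}d^{1-s/2}|x-x'|^\beta.
\]
The last constant is at most $L$. So $U$ satisfies \ref{h2} and both forms of \ref{h3}, and Theorem \ref{thm:lower} gives $\mathcal Q\ge\lambda/(\log d)^{16}$. \qed

\appendix

\section{Proof of Lemma \ref{lem:kernel}}\label{app:kernel}

Let $X$ be uniform on $\B_d$ and $t=1-|X|^2/d$. Since $|X|^2/d$ has the law $\mathrm{Beta}(d/2,1)$, for each fixed $n\ge0$ the moment
\begin{equation}\label{eq:beta}
\E t^n=\frac{\Gamma(n+1)\Gamma(d/2+1)}{\Gamma(d/2+n+1)}
\end{equation}
lies between two constant multiples of $d^{-n}$. Thus $(\int\varphi)^2/\vol(\B_d)=(\E t^k)^2/\E t^{2k}\ge c$, which is (i).

The even moments of a coordinate on the sphere of radius $\sqrt d$ are at most those of a standard Gaussian. Hence, for every rotation invariant random vector $X'$ in $\B_d$ and every unit vector $v$,
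\begin{equation}\label{eq:cap}
\PP(X'\cdot v\ge r)\le e^{-r^2/2},\qquad r\ge0.
\end{equation}
By the chain rule, $c_d^{-1}\nabla^j\varphi(X)[v_1,\dots,v_j]$ is a sum of at most $C$ terms. Each is bounded by $Ct^{k-j+i}d^{-(j-i)}$ times a product of $j-2i$ factors $|X\cdot v_l|$, for some $0\le i\le j/2$. By H\"older's inequality, \eqref{eq:beta} and \eqref{eq:cap}, each term has root mean square at most $Cd^{-k}\le C(\E t^{2k})^{1/2}$. Since $c_d^2\,\vol(\B_d)\,\E t^{2k}=1$, this proves (ii).

For (iii), the bound by $1$ is the Cauchy--Schwarz inequality. Split $\int\varphi(v)\varphi(v-u)\,dv$ along the hyperplane that bisects the segment from $0$ to $u$. The two halves are equal. By the Cauchy--Schwarz inequality and \eqref{eq:cap}, applied to the density $\varphi^2$, each is at most
\[
\Big(\int_{\{v\cdot u\ge|u|^2/2\}}\varphi(v)^2\,dv\Big)^{1/2}\le e^{-|u|^2/16}.
\]

\section{Proof of Lemma \ref{lem:signal}(ii) for the hidden well}\label{app:well}

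Write $\nu_\theta=(\gamma+99\nu')/100$, where $\nu'=(e^{\chi_1S_\theta}-1)\gamma/99$. This is a probability measure on the fixed disc $\B_*=\B(0,3\rho_0)$, with Lebesgue density at most $e^{t_\theta}\le e^{C\Lambda}$.

Let $f$ be smooth with $\gamma(|\nabla f|^2)=1$, and put $g=f-\gamma(f)$. The Gaussian Poincar\'e and log-Sobolev inequalities give $\gamma(g^2)\le1$ and $\gamma(g^2\log g^2)\le2$. Rothaus' lemma \cite[Lemma 5.1.4]{BGL} states that $\Ent_\nu((g+r)^2)\le\Ent_\nu(g^2)+2\nu(g^2)$ for every probability measure $\nu$ and every $r\in\R$. Also $\Ent_\nu(g^2)\le\nu(g^2\log g^2-g^2+1)$, and $g^2\log g^2+g^2\le g^4$. Therefore
\[
\Ent_{\nu_\theta}(f^2)\le\nu_\theta(g^2\log g^2+g^2+1)\le2+\nu'(g^4).
\]
In two dimensions, Trudinger's inequality \cite[Section 7.8]{GT} gives $\|g\|_{L^n(\B_*)}\le C\sqrt n\,\|g\|_{H^1(\B_*)}$ for all $n\ge2$. Here $\|g\|_{H^1(\B_*)}\le C$, because the density of $\gamma$ is bounded below on $\B_*$. It follows that
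\[
\nu'(g^4)\le\nu'(|g|^{4\Lambda})^{1/\Lambda}\le e^C\|g\|^4_{L^{4\Lambda}(\B_*)}\le C\Lambda^2.
\]
By homogeneity and $\gamma\le100\nu_\theta$, one concludes that $\Ent_{\nu_\theta}(f^2)\le C\Lambda^2\nu_\theta(|\nabla f|^2)$ for all smooth $f$.

\section{The two-scale step in Proposition \ref{prop:hard}(iii)}\label{app:two}

The argument is standard (see \cite{Lel}) and is included to display the constants. Write $\pi=\pi_\theta$ and $U=U_\theta$. Let $\mu=f\pi$ be a probability measure. By approximation, one may assume that $f$ is smooth, positive, and constant outside a compact set. Let $\mu^y$ and $\pi^y$ be the conditional laws of $z$ given $y$. Set
\[
\bar f(y)=\pi^y(f),\qquad I_1(y)=\mu^y(|\nabla_y\log f|^2),\qquad I_2(y)=\mu^y(|\nabla_z\log f|^2).
\]
By \eqref{eq:blocks}, $\pi^y$ is $(\lambda_0/2)$-strongly log-concave. Its log-Sobolev and transport inequalities \cite[Corollary 5.7.2 and Theorem 9.6.1]{BGL} read
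\[
\KL(\mu^y|\pi^y)\le I_2(y)/\lambda_0,\qquad W_2(\mu^y,\pi^y)^2\le4I_2(y)/\lambda_0^2,
\]
where $W_2$ is the Wasserstein distance. Differentiating $\bar f$ gives
\[
\nabla\log\bar f(y)=\mu^y(\nabla_y\log f)-\big(\mu^y(\nabla_yU)-\pi^y(\nabla_yU)\big).
\]
By \eqref{eq:blocks}, $\nabla_yU$ is $(\lambda_0/2)$-Lipschitz in $z$, so the last bracket has norm at most $I_2(y)^{1/2}$. Hence $|\nabla\log\bar f|^2\le2(I_1+I_2)$. The chain rule for the divergence, and the log-Sobolev inequality of the $y$-marginal, now give
\[
\KL(\mu|\pi)\le\frac{\mu(|\nabla\log\bar f|^2)}{2\alpha_1}+\frac{\mu(I_2)}{\lambda_0}\le\Big(\frac1{\alpha_1}+1\Big)\mu(|\nabla\log f|^2).
\]
This is \ref{h1} with $\alpha=\alpha_1/(2+2\alpha_1)$.

\end{document}
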